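# Nowhere smooth geodesics in the space of Kähler potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak geodesics between smooth Kähler potentials are $C^{1,1}$. They have been expected to be smooth almost everywhere, at least for generic endpoints. We disprove this. On every compact Kähler manifold of dimension at least two, we construct smooth endpoints whose geodesic is smooth on no open set. On every Kähler surface there are open sets of endpoints whose generic geodesic is singular on a set of almost full measure. For each $\alpha>0$, there are manifolds on which even partial $C^{2,\alpha}$ regularity fails generically in an open set of endpoints.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Give
$$\mathcal H=\{\varphi\in C^\infty(X):\ \omega_\varphi=\omega+i\partial\bar\partial\varphi>0\}$$
the $C^\infty$ topology, and put $S=\{\tau=t+is:0<t<1\}$. The *geodesic* from $\varphi_0\in\mathcal H$ to $\varphi_1\in\mathcal H$ is the unique continuous $\omega$-plurisubharmonic ($\omega$-psh) function $\Phi(x,\tau)=\Phi_t(x)$ on $X\times\bar S$, independent of $s$, with
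$$(\omega+i\partial\bar\partial\Phi)^{n+1}=0,\qquad \Phi_0=\varphi_0,\qquad\Phi_1=\varphi_1 .$$

### Previous results

Geodesics are $C^{1,1}$, by Chen [C] and Chu–Tosatti–Weinkove [CTW]. They need not be globally $C^2$, by Darvas–Lempert [DL], following Lempert–Vivas [LV]. Darvas [Da] found open sets of pairs not joined by smooth geodesics, and Hu [H] found arbitrarily close such pairs. These results exclude global regularity, but they do not show that the singular set is large.

Chen–Tian [CT] proposed a partial regularity theory with a disc in place of $S$. Ross–Witt Nyström [RW] showed that the disc solution can degenerate on an open set. Xiao–Yao [XY] recently did the same for geodesics; see also [GS]. Those results concern the rank of the complex Hessian, not differentiability.

Chen–Feldman–Hu [CFH] proved finite higher regularity for nearby endpoints and posed two problems.

* **Conjecture/Question 1.4.** Are two generic smooth potentials joined by a "nearly smooth" geodesic? They "expect the Kähler forms involved in geodesic segment to be smooth almost everywhere".
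* **Conjecture/Question 1.1.** Does each $\varphi_0$ have a neighbourhood whose generic element is joined to $\varphi_0$ by a smooth nondegenerate geodesic?

To my knowledge, no geodesic with smooth Kähler endpoints was known whose singular set has an interior point.

### New results

A function is *nowhere* $C^{k,\alpha}$ (or nowhere smooth) in $U$ if it has this regularity on no nonempty open subset of $U$. A property is *generic* in $\mathcal U_0\times\mathcal U_1$ if it holds outside a meagre set of pairs and also, for every fixed $\varphi_0\in\mathcal U_0$, outside a meagre set of $\varphi_1\in\mathcal U_1$.

**Theorem A.** *Let $n\ge2$ and let $\omega$ be real analytic. Every neighbourhood of $0$ in $\mathcal H$ contains a $\varphi$ such that the geodesic from $0$ to $\varphi$ is nowhere smooth in $X\times S$. In fact $\Phi_t$ is nowhere smooth in $X$ for every rational $t\in(0,1)$.*

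Every Kähler class contains real analytic Kähler forms: take the Bott–Chern harmonic representative for an analytic Hermitian metric, and approximate the potential.

**Theorem B.** *(i) Let $(X,\omega)$ be any compact Kähler surface, or its product with a compact Kähler manifold. There are open sets $X_0\subset X$, with complement of arbitrarily small volume, that have the following property. Every neighbourhood of $0$ in $\mathcal H$ contains nonempty open sets $\mathcal U_0\ni0$ and $\mathcal U_1$ such that, generically in $\mathcal U_0\times\mathcal U_1$, $\Phi_t$ is nowhere smooth in $X_0$ for every rational $t\in(0,1)$.*

*(ii) For any $(X,\omega)$ with $n\geq2$, every neighbourhood of $0$ contains nonempty open sets $\mathcal U_0\ni0$ and $\mathcal U_1$ for which the generic geodesic is not smooth.*

So both questions have negative answers when "generic" is understood in the sense of Baire.

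**Theorem C.** *For every $n\ge2$ and $\alpha\in(0,1)$ there are a projective $n$-fold $(X,\omega)$, nonempty open sets $\mathcal U_0,\mathcal U_1\subset\mathcal H$, and a nonempty open set $\mathcal O\subset X\times(0,1)$ such that, generically in $\mathcal U_0\times\mathcal U_1$, the geodesic is nowhere $C^{2,\alpha}$ in $\mathcal O$.*

All these geodesics satisfy $\omega_{\Phi_t}\ge c\,\omega$ with $c>0$, so degeneration plays no role.

The next result contrasts with Lempert's theorem [L] that the pluricomplex Green function of a smooth strongly convex domain is smooth away from its pole.

**Corollary D.** *Let $\mathbb B\subset\mathbb C^N$ be the unit ball, $N\ge3$. There are smooth strongly convex bodies $E\subset\mathbb B$, arbitrarily $C^\infty$-close to a concentric ball, whose relative extremal function*
$$u_E=\sup\{u\in \mathrm{PSH}(\mathbb B):u\le0,\ u|_E\le-1\}$$
*is nowhere smooth in $\mathbb B\setminus E$.*

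We do not treat $n=1$, and we do not decide whether a geodesic can be nowhere $C^2$ in an open set.

### Method

The key idea comes from Yao [Y1, Y2]. To a holomorphic disc he attaches a function that is harmonic along the disc and affine across it. Convexity lets him cut this function off by a maximum. The result is a global subsolution, which proves that the disc is a leaf of the true weak solution.

Yao uses this to prove smoothness over a disc. We apply it to infinite strips, replacing convexity by a Lyapunov metric, and use it to prove roughness. The boundaries of the leaves are orbits of a Hamiltonian flow, and a change of the data at time $T$ along an orbit has influence about $e^{-\pi T}$. If orbits separate at rate $e^{\lambda T}$, this rules out more than $\pi/\lambda$ derivatives.

## 2. Preliminaries

We use the standard envelope description: $\Phi$ is the largest bounded $\omega$-psh function on $X\times S$ whose upper limits on $\{t=j\}$ are at most $\varphi_j$. It is convex in $t$, satisfies $|\dot\Phi|\le\|\varphi_1-\varphi_0\|_\infty$, and is monotone and $1$-Lipschitz in the endpoints for the sup norm. Dots denote $t$-derivatives.

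Write locally $\omega=i\partial\bar\partial\rho$. A smooth function $\Psi(x,\tau)$ is *admissible* if $g_{j\bar k}=P_{j\bar k}>0$, where $P=\rho+\Psi$. Completing the square in the Levi form of $P$ gives
$$\operatorname{Levi}P\,(v,1)=\mathfrak c(\Psi)+|v-V_\Psi|_g^2,\qquad V_\Psi^j=-g^{j\bar k}P_{\tau\bar k}.$$
An admissible $\Psi$ is therefore $\omega$-psh exactly when $\mathfrak c(\Psi)\ge0$, and the geodesic equation is $\mathfrak c(\Psi)=0$. The quantity $\mathfrak c$ is a smooth function of the Levi form, with linearization $u\mapsto \operatorname{Levi}u\,(V_\Psi,1)$.

**Lemma 1.** *Let $O\subset X\times S$ be open, and let $u,G$ be bounded and continuous on $\bar O$. Suppose that, in $O$, $u$ is $\omega$-psh and $G$ is admissible with $\mathfrak c(G)\le0$. If $u\le G$ on $\partial O$, then $u\le G$ in $O$.*

*Proof.* Otherwise, for small $\sigma>0$, the function $u-G+\sigma(2t^2-s^2-2)$ has a positive interior maximum. At that point $\rho+G-\sigma(2t^2-s^2-2)$ touches a psh function from above, up to a constant. Its Levi form is thus nonnegative. But its value on $(V_G,1)$ is $\mathfrak c(G)-\sigma/2<0$. ∎

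We normalize the Hamiltonian field $Y$ of $H$ for a symplectic form $\omega'$ by $\iota_Y\omega'=\frac12dH$. The next lemma goes back to Semmes [S] and Donaldson [Do].

**Lemma 2.** *Let $f^0_\tau$, $\tau\in\bar S$, be a smooth family of diffeomorphisms of $X$, holomorphic in $\tau\in S$. Suppose $f^0_{is}$ is the Hamiltonian flow of $H^0\in C^\infty(X)$ for $\omega$. Then*
$$\Phi^0_t=\int_0^tH^0\circ (f^0_{t'})^{-1}dt'$$
*is an admissible geodesic, with $\omega_{\Phi^0_t}=(f^0_t)_*\omega$ and $\partial_\tau f^0_\tau=V_{\Phi^0}$.*

*Proof.* Boundary uniqueness for holomorphic maps gives $f^0_{\tau+is}=f^0_\tau\circ f^0_{is}$. Push the Poisson bivector at a fixed point forward by $f^0_\tau$. Its $(2,0)$-part is holomorphic in $\tau$ and vanishes for $t=0$, so it vanishes identically. Thus $(f^0_\tau)_*\omega$ has type $(1,1)$, and it is positive by continuity.

Let $\Omega$ be the pullback of $\omega$ under $(x,\tau)\mapsto (f^0_\tau)^{-1}(x)$. Its kernel is tangent to the holomorphic graphs $\tau\mapsto f^0_\tau(x)$, so $\Omega$ is a semipositive $(1,1)$-form of rank $n$. Moreover,
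$$\iota_{\partial_s}\Omega=-\tfrac12d\dot\Phi^0=\iota_{\partial_s}(\omega+i\partial\bar\partial\Phi^0).$$
The closed $(1,1)$-form $\Omega-\omega-i\partial\bar\partial\Phi^0$ is annihilated by $\partial_s$, hence by $\partial_t$. It is therefore pulled back from $X$, and it vanishes because it does so on the slice $\tau=0$. ∎

Call such a $\Phi^0$ a *subcritical model* if $\|Df^0_{is}\|\le Ce^{\Lambda|s|}$ for some $0\le\Lambda<\pi/2$. Its *leaves* are the maps $\tau\mapsto f^0_\tau(x)$. The zero geodesic is an example.

## 3. A stability theorem

**Theorem 3.** *Let $\Phi^0$ be a subcritical model. There are $\epsilon_0,C>0$ with the following property. Suppose $\Psi\in C^\infty(X\times[0,1])$ satisfies*
$$\|\Psi-\Phi^0\|_{C^{10}}\le\epsilon_0,\qquad\|\mathfrak c(\Psi)\|_{C^2}\le\epsilon,\qquad 0<\epsilon\le\epsilon_0 .$$
*Let $\Phi$ be the geodesic from $\Psi_0$ to $\Psi_1$, and put $H=\dot\Phi_1$.*

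**(a)** *$\|H-\dot\Psi_1\|_{C^{1,1}}+\sup_t\|\Phi_t-\Psi_t\|_{C^{1,1}}\le C\epsilon^{1/6}$. In particular, the Hamiltonian field $Y$ of $H$ for $\omega_{\Psi_1}$ is Lipschitz. Denote its flow by $\phi_s$.*

**(b)** *There are smooth maps $f^y:\bar S\to X$, $y\in X$, holomorphic in $S$, whose graphs partition $X\times S$. We call them leaves. The function $\rho+\Phi$ is harmonic along them, and*
$$f^y(1+is)=\phi_s(y),\qquad|\partial_\tau f^y-V_\Psi|\le C\epsilon^{1/6}.$$

**(c)** *For each $t\in(0,1)$, the map $y\mapsto f^y(t)$ is Lipschitz.*

**(d)** *For each $y$ there is a bounded continuous $\omega$-psh function $F$ on $X\times\bar S$, equal to $\Phi$ on the graph of $f^y$, with $F\le\Phi-C^{-1}d(x,f^y(\tau))^2$.*

**(e)** *Suppose $\Psi=\Phi^0+t\psi$. If a leaf $f$ of $\Phi^0$ has $f(1+i\mathbb R)\cap\operatorname{supp}\psi=\emptyset$, then $f$ is a leaf of $\Phi$, and $\Phi=\Phi^0$ along it.*

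*Proof.* Distances and exponential maps refer to the Riemannian metric $g_0$ of $\omega$. We decrease $\epsilon_0$ finitely many times; this does not affect the other constants.

**Step 1: a weight.** Fix $\nu$ with $2\Lambda<\nu<\pi$, and define a Riemannian metric
$$q=\int_{-R}^R\sinh(\nu(R-|s|))\,(f^0_{is})^*g_0\,ds .$$
Integrating by parts, for large $R$ we get
$$\partial_s^2\big|_{s=0}(f^0_{is})^*q=\nu^2q-2\nu\cosh(\nu R)g_0+\nu\big((f^0_{iR})^*g_0+(f^0_{-iR})^*g_0\big)\le\nu^2q .$$
Put $q_t=(f^0_t)_*q$, and rescale so that $q_t\ge g_0$. Set
$$a=\tfrac12\cos\tfrac\nu2>0,\qquad\beta(t)=\cos\big(\nu(t-\tfrac12)\big)-2a .$$
Then $\beta$ is comparable to $t(1-t)$, and $\beta''\le-2a\nu^2$. Let $b$ denote either $\beta$ or $\beta+a$. In both cases $b''+\nu^2b\le-a\nu^2$. Since $q_t(Df^0_\tau\zeta)=q(Df^0_{is}\zeta)$, it follows that
$$(\partial_t^2+\partial_s^2)\big[b\,q_t(Df^0_\tau\zeta)\big]\le-a\nu^2q_t(Df^0_\tau\zeta).\tag{1}$$

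Near the diagonal define $Q(x,y,\tau)=b(t)\,q_t(\exp_y^{-1}x)$ and
$$N(x,y,t)=\operatorname{Levi}Q\,\big(V_{\Phi^0}(x,t),V_{\Phi^0}(y,t),1\big).$$
Thus $N$ is $\partial_\tau\partial_{\bar\tau}Q$ along pairs of leaves of $\Phi^0$. By Taylor expansion and (1), the function $z\mapsto N(\exp_yz,y,t)$ has negative definite Hessian at $0$. Fix $r,c_0>0$ such that this Hessian is at most $-c_0$ for $|z|\le r$, uniformly in $y$ and $t$.

**Step 2: stationary curves.** As in [CT, CFH], exhaust $S$ by long discs $D_R$, obtained by attaching translates of two fixed smooth convex caps to $S\cap\{|s|\le R\}$. Let $D$ be $S$ or some $D_R$, $R\ge1$. All constants are independent of $D$.

A *stationary curve* is a pair $(f,\xi)$, smooth on $\bar D$, such that:

* $f:D\to X$ is holomorphic;
* $\xi$ is a section of $f^*T^{*1,0}X$ vanishing on $\partial D$;
* $\xi_j+P_j(f(\tau),\tau)$ is holomorphic in local coordinates.

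The last condition reads
$$\partial_{\bar\tau}\xi_j=-g_{j\bar k}\,\overline{(f'-V_\Psi)^k}.\tag{2}$$
Call $\|\xi\|_{C^2(\bar D)}$ the *size* of the curve.

Suppose the size is at most $\eta$, where $\epsilon\le\eta\le1$. By (2), $|f'-V_\Psi|\le C\eta$, and the first two derivatives of $f$ are bounded. Let $\ell$ be the bounded solution of
$$\ell_{\tau\bar\tau}=-\mathfrak c(\Psi)(f,\tau)-|f'-V_\Psi|_g^2,\qquad\ell|_{\partial D}=0 .$$
Then $P(f,\tau)+\ell$ is harmonic. The maximum principle and the inequality $\operatorname{dist}(\tau,\partial D)\le C\beta$ give
$$-C\epsilon\beta\le\ell\le C\eta\beta,\qquad|\xi|\le C\eta\beta.\tag{3}$$

**Step 3: barriers.** On the tube $\{x=\exp_{f(\tau)}z:|z|\le r\}$ put
$$u^\pm=\ell+2\operatorname{Re}\xi(z)\pm\delta\, b\,q_t(z).$$
We claim that there are $A,\delta_0>0$ such that, whenever $A\eta\le\delta\le\delta_0$, the functions $\Psi+u^\pm$ are admissible and
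$$\mathfrak c(\Psi+u^+)\le0\le\mathfrak c(\Psi+u^-).\tag{4}$$

Let $G=\rho+\Psi+u^\pm$. Use the local holomorphic coordinates $(\zeta,\tau)=(x-f(\tau),\tau)$, which leave $\mathfrak c$ unchanged. At $\zeta=0$, $G$ is harmonic in $\tau$ and $G_j$ is holomorphic in $\tau$. Hence $G_{\tau\bar\tau}=O(|\zeta|^2)$ and $G_{j\bar\tau}=O(|\zeta|)$. So $\mathfrak c(\Psi+u^\pm)$ and its $z$-gradient vanish at $z=0$.

For fixed $\tau$, the Levi form of $\ell+2\operatorname{Re}\xi(z)$ is $O(\eta)$ in the $C^2$ norm in $x$, and that of $\delta bq_t(z)$ is $O(\delta)$. This gives admissibility. Linearizing $\mathfrak c$ gives, in the same norm,
$$\mathfrak c(\Psi+u^\pm)=\pm\delta N(x,f(\tau),t)+O(\eta+\delta\epsilon_0+\delta^2).$$
For $A$ large and $\delta_0,\epsilon_0$ small, $\pm\mathfrak c(\Psi+u^\pm)$ is therefore concave in $z$. This proves (4).

Now we cut off as in [Y1]. Put $\kappa=\delta r^2/2$. After increasing $A$, the function $\Psi-\kappa b$ is $\omega$-psh. By (3), we also have $u^-<-\kappa b$ and $u^+>\kappa b$ when $|z|=r$ and $\tau\in D$. Hence
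$$F=\begin{cases}\Psi+\max(u^-,-\kappa b)&\text{in the tube},\\ \Psi-\kappa b&\text{outside it}\end{cases}\tag{5}$$
is bounded, continuous and $\omega$-psh on $X\times D$, and $F\le\Psi$ on $X\times\partial D$.

**Step 4: an a priori estimate.** Put $\eta_0=\delta_0/A$. We claim that a stationary curve of size at most $\eta_0$ has size at most $C\epsilon^{1/6}$.

Take $\delta=\delta_0$ and $b=\beta$. Since $\mathfrak c(\Psi+C\epsilon\beta)\le0$, Lemma 1 gives $F\le\Psi+C\epsilon\beta$. With (3), this yields
$$2\operatorname{Re}\xi(z)\le C\epsilon+C|z|^2\qquad(|z|\le r).$$
Thus $|\xi|\le C\sqrt\epsilon$.

Let $\mathcal W\to X$ be the holomorphic affine bundle of Semmes and Donaldson. It is obtained by gluing local cotangent bundles by the translations $\partial(\rho-\rho')$, where $\rho,\rho'$ are local potentials. The graphs $\Lambda_\tau$ of $\partial_xP(\cdot,\tau)$ are maximal totally real submanifolds of $\mathcal W$. Stationary curves correspond exactly to holomorphic maps
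$$\gamma=(f,\xi+\partial_xP):\bar D\to\mathcal W,\qquad\gamma(\tau)\in\Lambda_\tau\ \text{ for }\tau\in\partial D .$$
Our $\gamma$ lies in a fixed compact set and has bounded derivative. The standard interior and boundary estimates for holomorphic curves with totally real boundary conditions [MS, Appendix B], applied to its graph, give $\|\xi\|_{C^3}\le C$. Interpolation between $C^0$ and $C^3$ proves the claim.

**Step 5: existence.** Fix $D=D_R$ and $(x_0,\tau_0)\in X\times D$. Consider $\Psi^\sigma=\Phi^0+\sigma(\Psi-\Phi^0)$ for $\sigma\in[0,1]$. Steps 2–4 apply to $\Psi^\sigma$, with $C\epsilon_0$ in place of $\epsilon$.

Consider the set of $\sigma$ for which $\Psi^\sigma$ has a stationary curve of size at most $\eta_0$ with $f(\tau_0)=x_0$. It contains $0$, and it is closed by the $C^3$ bound. By Step 4, such curves have size at most $\eta_0/2$. So the implicit function theorem shows that the set is open, provided the linearized problem is invertible.

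Scaling $\xi$ to zero deforms $\gamma$, relative to its boundary, to a map along which the totally real spaces $T\Lambda_\tau$ extend over $D$. The Maslov index is thus zero. By Riemann–Roch [MS, Appendix C], the linearized problem has real index $2n$. The constraint at $\tau_0$ lowers the index to $0$, so it suffices to prove injectivity.

Let $(\zeta,\theta)$ be a holomorphic section of $\gamma^*T\mathcal W$, tangent to $\Lambda_\tau$ on $\partial D$, whose base component $\zeta$ vanishes at $\tau_0$. Let $G=\rho+\Psi^\sigma+u^-$, with $\delta=\delta_0$ and $b=\beta$. Let $G_2(\cdot,\tau)$ be the quadratic Taylor term of $G(\cdot,\tau)$ at $f(\tau)$ in local coordinates. The Taylor terms of degree zero and one are pluriharmonic, so $G_2$ is a limit of rescaled psh functions and is psh. Hence
$$h=\operatorname{Re}(\theta_j\zeta^j)-G_2(\zeta,\tau)$$
is superharmonic.

The function $h$ is independent of coordinates. Indeed, it is the real part of the pairing of $\zeta$ with the vertical component of $(\zeta,\theta)$ relative to the graph of $\partial_xG$. On $\partial D$ it equals $\delta_0\beta q_t(\zeta)\ge0$. Since $h(\tau_0)=0$, we get $h\equiv0$. So $\zeta$ vanishes on the caps, where $\beta>0$, and hence everywhere. Then $\theta$ is holomorphic with zero boundary values, so $\theta=0$.

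We thus obtain a curve for $\sigma=1$. Let $R\to\infty$, and then let $\tau_0$ tend to boundary points. By compactness, every point of $X\times\bar S$ lies on a stationary curve over $S$ of size at most $\eta_0$. Call all such curves *leaves*. By Step 4, their size is at most $\eta:=C\epsilon^{1/6}$.

**Step 6: identification with $\Phi$.** Put $w=\Phi-\Psi$. The envelope property and Lemma 1 give $|w|\le C\epsilon\beta$. For a leaf, take $\delta=A\eta$ and $b=\beta$. The envelope property gives $F\le\Phi$, and Lemma 1 in the tube gives $\Phi\le\Psi+u^+$. Therefore
$$|w-\ell-2\operatorname{Re}\xi(z)|\le A\eta\,\beta\,q_t(z)\qquad(|z|\le r).\tag{6}$$
In particular $w=\ell$ on the leaf, so $\rho+\Phi$ is harmonic there.

Next form $F$ with $\delta=\delta_0\ge2A\eta$ and either choice of $b$. In the tube, (6) shows that $w-u^-$ lies between $\frac12\delta_0bq_t(z)$ and $\frac32\delta_0bq_t(z)$. Everywhere, $w+\kappa b$ lies between $\frac12\kappa b$ and $\frac32\kappa b$. Hence, on all of $X\times\bar S$,
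$$C^{-1}b\,d(x,f(\tau))^2\le\Phi-F\le C\,b\,d(x,f(\tau))^2.\tag{7}$$
The choice $b=\beta+a$ proves (d).

**Step 7: the boundary flow.** Divide (6) by $1-t$ and let $t\to1$. With $y=f(1+is)$, we get
$$|\dot w_1(\exp_yz)-\dot w_1(y)-2\operatorname{Re}\dot\xi(z)|\le C\eta|z|^2\qquad(|z|<r).$$
This estimate and (6) are two-sided quadratic Taylor bounds at every point, so they prove (a). They also show that $\dot\xi=\partial\dot w_1$ on $t=1$.

On that line $\partial_{\bar\tau}\xi=\frac12\dot\xi$, so (2) becomes $g_{j\bar k}\overline{f'^k}=-\frac12H_j$. This says that $\partial_sf=Y(f)$. By uniqueness for Lipschitz differential equations and boundary uniqueness for holomorphic maps, a leaf is determined by $y=f(1)$. Denote it by $f^y$.

**Step 8: comparing leaves.** Take $F$ from (7) for $f^y$, with $b=\beta$. Let $h$ be the restriction of $\Phi-F$ to the graph of $f^{y'}$. It is nonnegative and superharmonic. If the two graphs meet over $S$, then $h\equiv0$, and the leaves coincide. This completes (b).

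Fix $t_0\in(0,1)$ and a small disc $D'$ centred at $t_0$. The mean value inequality and Hopf's lemma give $h(t)\ge c(1-t)\int_{D'}h$ for real $t$ near $1$. Let $t\to1$ and use (7):
$$\int_{D'}d(f^y,f^{y'})^2\le C(t_0)\,d(y,y')^2 .$$
Leaves have uniformly bounded derivative, so for $y'$ near $y$ both map $D'$ into one chart. The mean value inequality for their holomorphic difference now gives (c).

Finally, in the situation of (e), put $\xi=-t\,\partial\psi(f)$. Then $(f,\xi)$ is stationary for $\Psi$, has size at most $C\epsilon_0\le\eta_0$, and has $\ell=-t\psi(f)$. So it is a leaf, and (6) gives $\Phi=\Phi^0$ along it. ∎

The flow $\phi_s$ preserves $H$ and the volume form $\omega_{\Psi_1}^n$.

## 4. Expansion forces roughness

Let $\lambda>0$. Call a point $y$ *$\lambda$-unstable* for a flow $\phi_s$ if for every $r>0$ there are $c,C>0$ with the following property. For all large $T$ and all $\sigma\in(0,1)$, the set
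$$\{\phi_s(y'):\ d(y,y')\le Ce^{-\lambda T},\ \ T\le s\le T+C\}$$
contains at least $c\sigma^{-2}$ points that lie within $r$ of $\phi_T(y)$ and have mutual distances at least $\sigma$. Multiplying the vector field by $\vartheta>0$ replaces $\lambda$ by $\vartheta\lambda$.

**Proposition 4.** *In the setting of Theorem 3, let $y$ be $\lambda$-unstable. Let $O$ be a neighbourhood of a limit point of $\phi_T(y)$ as $T\to+\infty$. Fix $t\in(0,1)$, a coordinate ball $U\ni f^y(t)$, and $k+\alpha>\pi/\lambda$ with $0<\alpha<1$. Let $\Phi^v$ be the geodesic from $\Psi_0$ to $\Psi_1-v$.*

*Then $\sup_v\|\Phi^v_t\|_{C^{k,\alpha}(U)}=\infty$, where $v$ ranges over the functions supported in $O$ in any given neighbourhood of $0$ in $C^\infty(X)$.*

*Proof.* Suppose the supremum is finite. Then the functions $W=\Phi_t-\Phi^v_t$ are uniformly bounded in $C^{k,\alpha}(U)$. Put $\gamma=k+\alpha$ and $x=f^y(t)$. Let $T\to\infty$ along a sequence for which $\phi_T(y)$ converges to the given limit point.

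Set $d=C_1e^{-\lambda T}$. By Theorem 3(c), we can choose $C_1$ so that $|f^{y'}(t)-x|\le d$ for all $y'$ in the definition of instability. Fix points $e_1,\dots,e_p$ in the unit ball such that a polynomial of degree at most $k$ is determined by its values on them. Put $x_i=x+de_i$. Taylor's theorem gives
$$\sup_{|x'-x|\le d}|W(x')|\le C\big(\max_i|W(x_i)|+d^\gamma\big).\tag{8}$$

Write $x_i=f^{y_i}(t)$, put $T'=\gamma\lambda T/\pi$, and let
$$Z=\{\phi_s(y_i):|s|\le T',\ 1\le i\le p\}.$$
This is a union of $p$ curves of length $O(T)$. Its $2\sigma$-neighbourhood therefore contains at most $CT/\sigma$ points with mutual distances at least $\sigma$. Take $\sigma=T^{-2}$, so that $CT/\sigma<c\sigma^{-2}$ for large $T$. Instability then provides a point $z=\phi_{s_*}(y')$, lying in a fixed compact subset of $O$, with
$$\operatorname{dist}(z,Z)\ge2\sigma,\qquad T\le s_*\le T+C,\qquad |f^{y'}(t)-x|\le d .$$

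Let $v$ be a rescaled bump function with $0\le v\le\sigma^m$, supported within $\sigma$ of $z$ and equal to $\sigma^m$ within $\sigma/2$ of $z$. Fix $m\ge3$ so large that $v$ lies in the given neighbourhood for large $T$. Then $W\ge0$ and $v\le\sigma\operatorname{dist}(\cdot,Z)^2$.

*Upper bound.* Let $F_i$ be the function of Theorem 3(d) for $y_i$. For large $T$, we have $F_i\le\Psi_1-v$ at $\tau=1+is$ with $|s|\le T'$. Let $h$ be the harmonic measure in $S$ of $\{1+is:|s|\ge T'-1\}$. Since $v\le1$, the function $F_i-h$ is a competitor in the envelope defining $\Phi^v$. Hence
$$W(x_i)\le h(t)\le Ce^{-\pi T'}=Ce^{-\gamma\lambda T}.$$
By (8), $W(f^{y'}(t))\le Ce^{-\gamma\lambda T}$.

*Lower bound.* Along $f^{y'}$, the function $\Phi-\Phi^v$ is bounded and superharmonic, with boundary values $0$ and $v(\phi_sy')$. The orbit of $y'$ spends time at least $c\sigma$ within $\sigma/2$ of $z$. The Poisson formula for the strip gives
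$$W(f^{y'}(t))\ge\int_{\mathbb R}\frac{\sin\pi t}{2(\cosh\pi s+\cos\pi t)}\,v(\phi_sy')\,ds\ge c\,T^{-2m-2}e^{-\pi T}.$$
Since $\gamma\lambda>\pi$, the two bounds contradict each other for large $T$. ∎

**The Baire argument.** For fixed $t$, $U$ and $M_0$, the condition $\|\Phi_t\|_{C^{k,\alpha}(U)}\le M_0$ is closed in the endpoints, by Arzelà–Ascoli. Let $\mathcal P$ be an open subset of a closed affine subspace of $C^\infty(X)^2$. Suppose Proposition 4 applies at each point of $\mathcal P$, with small perturbations $v$ staying in $\mathcal P$. Then these closed sets have empty interior in $\mathcal P$. So the endpoints with $\|\Phi_t\|_{C^{k,\alpha}(U)}<\infty$ form a meagre set. We apply this to all rational $t$ and all $U$ in a countable base.

We next give a robust criterion for instability, of the usual cone-field type. Call a smooth vector field $Y^0$ *$\lambda$-expanding* on a compact set $K$ if there is a smooth field $B$ of quadratic forms near $K$ such that, at every point of $K$:

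* $\mathcal L_{Y^0}B-2\lambda B$ is positive definite;
* $B$ takes a positive value;
* $B(Y^0)<0$.

**Lemma 5.** *Let $Y^0$ be $\lambda$-expanding on $K$, and let $Y$ be sufficiently close to $Y^0$ in the Lipschitz norm. Then every point whose forward $Y$-orbit stays in $K$ is $\lambda$-unstable.*

*Proof.* Put $\mathcal B(x,x')=B(\exp_x^{-1}x')$ and $d=d(x,x')$. The derivative of $\mathcal B$ along $(Y^0,Y^0)$ is $(\mathcal L_{Y^0}B)(\exp_x^{-1}x')+O(d^3)$. Since $\mathcal B$ vanishes to second order on the diagonal, replacing $Y^0$ by $Y$ changes this by $O(\|Y-Y^0\|_{C^{0,1}}d^2)$.

So there is $r_1>0$ such that, for two $Y$-orbits within $r_1$ of $K$ and of each other,
$$\partial_s\mathcal B\ge2\lambda\mathcal B+c\,d^2,\qquad|\partial_sd^2|\le Cd^2 .$$
For small $c_1>0$, the condition $\mathcal B\ge c_1d^2$ is therefore preserved in forward time. Pairs satisfying it obey
$$d(\phi_sx,\phi_sx')\le C_2e^{-\lambda(T-s)}d(\phi_Tx,\phi_Tx'),\qquad0\le s\le T,\tag{9}$$
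provided they remain in this region up to time $T$.

Suppose the forward orbit of $y$ stays in $K$. Choose a short arc $\Gamma$ starting at $y$, all of whose pairs satisfy $\mathcal B\ge c_1d^2$. Fix $r<r_1/C_2$. Let a subarc $\Gamma'$ grow continuously from $\{y\}$, and stop when $\operatorname{diam}\phi_T\Gamma'$ first equals $r$. By (9) and continuity, until then
$$\operatorname{diam}\phi_s\Gamma'\le C_2re^{-\lambda(T-s)}<r_1\qquad(0\le s\le T).$$
For large $T$, the case $s=0$ shows that we do stop before exhausting $\Gamma$.

Since $B(Y^0)<0$, the chords of $\phi_T\Gamma'$ make a definite angle with $\pm Y^0$. If $r$ and $Y-Y^0$ are small, it follows that
$$d(\phi_sx,\phi_{s'}x')\ge c\big(d(x,x')+|s-s'|\big)$$
for $x,x'\in\phi_T\Gamma'$ and $s,s'\in[0,r]$. An arc of diameter $r$ contains at least $r/\sigma$ points with mutual distances at least $\sigma$. Flowing these gives the required $c(r)\sigma^{-2}$ points within $Cr$ of $\phi_T(y)$. Since $r$ is arbitrarily small, the lemma follows. ∎

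Let $M$ be the unit tangent bundle of a closed surface of curvature $-1$, and let $\mathsf G$ be its geodesic vector field.

**Lemma 6.** *On $M\times\mathbb T^m\times\mathbb R^{m+1}$, with coordinates $\theta$ and $I$ on the last two factors, let*
$$Y^0=\mu(I)\mathsf G+\sum_j\mu_j(I)\partial_{\theta_j}.$$
*If $|\mu|>\lambda>0$ on a compact set $R$, then $Y^0$ is $\lambda$-expanding on $\{I\in R\}$. This remains true after taking the product with a compact manifold on which the flow is trivial.*

*Proof.* There is a coframe $a_0,a_+,a_-$ on $M$, with $a_\pm$ defined up to sign, such that
$$a_0(\mathsf G)=1,\quad a_\pm(\mathsf G)=0,\quad\mathcal L_{\mathsf G}a_0=0,\quad\mathcal L_{\mathsf G}a_\pm=\pm a_\pm .$$
Where $\mu>\lambda$, take $B=a_+^2-a_-^2-a_0^2-|d\theta|^2-A|dI|^2$. Then $\frac12(\mathcal L_{Y^0}B-2\lambda B)$ equals
$$(\mu-\lambda)a_+^2+(\mu+\lambda)a_-^2+\lambda\big(a_0^2+|d\theta|^2+A|dI|^2\big)-a_0\,d\mu-\sum_j d\theta_j\,d\mu_j .$$
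This is positive definite for large $A$, and the other two conditions are clear. Where $\mu<-\lambda$, exchange $a_+$ and $a_-$. For a product, subtract a metric on the extra factor from $B$. ∎

## 5. Proof of Theorem B

Givental [G] proved that a closed nonorientable surface whose Euler characteristic is a negative multiple of $4$ has a Lagrangian embedding in $\mathbb R^4$. Fix such a surface $L$, with a hyperbolic metric. By Weinstein's neighbourhood theorem and scaling, $\{|p|\le3\}\subset T^*L$ embeds symplectically in $\mathbb R^4$. On $T^*L\setminus L\cong M\times(0,\infty)$, the Hamiltonian field of $|p|$ is a nonzero constant multiple of $\mathsf G$.

**(i)** Let $X$ be a surface. Finitely many disjoint homothetic copies of the shell $\{1\le|p|\le2\}$, placed in Darboux charts, cover all but an arbitrarily small volume of $X$. Indeed, such copies fill a fixed fraction of any open set, and one can iterate.

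Let $K$ be their union, and let $X_0$ be a union of slightly thinner open shells. Choose $H_1\in C^\infty(X)$ equal near each shell to the multiple of $|p|$ whose Hamiltonian field is $\mathsf G$. By Lemma 6, the Hamiltonian field $Y^0$ of $H_1$ is $\frac12$-expanding on $K$. For a product manifold, pull back $K$, $X_0$ and $H_1$ from the surface.

The geodesic equation $\ddot\Phi=g^{j\bar k}\dot\Phi_j\dot\Phi_{\bar k}$ recursively determines a formal solution $\sum_{j\ge1}t^jH_j$ with smooth coefficients. For small $\vartheta>0$ put
$$\Psi=\sum_{j=1}^{11}(\vartheta t)^jH_j+(1-t)\psi_0+t\psi_1,\qquad\|\psi_0\|_{C^{10}},\ \|\psi_1\|_{C^{10}}<\vartheta^{12}.$$
Then $\|\mathfrak c(\Psi)\|_{C^2}\le C\vartheta^{12}$. Apply Theorem 3 with $\Phi^0=0$. We get
$$\vartheta^{-1}H=H_1+O(\vartheta)\ \text{ in }C^{1,1},\qquad \vartheta^{-1}Y=Y^0+O(\vartheta)\ \text{ in }C^{0,1},$$
and all leaves have derivative $O(\vartheta)$.

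If $f^y(t)\in X_0$, then $y$ is within $O(\vartheta)$ of $X_0$. Conservation of $H$ prevents its orbit from reaching $\partial K$. By Lemma 5, $y$ is $\vartheta/2$-unstable.

Proposition 4 and the Baire argument now apply to every ball $U\subset X_0$, whether or not $\psi_0$ is held fixed. Take for $\mathcal U_0$ and $\mathcal U_1$ small neighbourhoods of $0$ and of $\sum_{j=1}^{11}\vartheta^jH_j$. The latter function tends to $0$ in $C^\infty$ as $\vartheta\to0$.

**(ii)** Choose $H_1$ quadratic in a Darboux ball $U$, so that $Y^0$ is linear and diagonal there, with eigenvalues $\pm1$. Define $\Psi$ as above. By the unstable manifold theorem for Lipschitz-small perturbations of a hyperbolic linear system [Sh, Chapter 5], $\vartheta^{-1}Y$ has a zero $y$ near the origin. Through $y$ passes an $n$-dimensional Lipschitz graph on which the backward flow contracts at rate at least $\frac12$. Since $n\ge2$, the point $y$ is $\vartheta/2$-unstable for $Y$. Apply the Baire argument with $t=\frac12$ and a fixed coordinate ball about the origin. ∎

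## 6. Proof of Theorem C

Let $\Sigma$ be a closed hyperbolic Riemann surface, and give $X=\Sigma\times\bar\Sigma$ the product metric. By residual finiteness of surface groups, the injectivity radius $\operatorname{inj}\Sigma$ can be arbitrarily large.

Give the strip $\{|\operatorname{Im}\zeta|<\pi/2\}$ its hyperbolic metric $|d\zeta|/\cos\operatorname{Im}\zeta$. For a unit tangent vector $m\in M$ of $\Sigma$, let $\pi_m$ be the holomorphic covering of $\Sigma$ by this strip that maps the real axis to the geodesic with initial vector $m$. Then
$$\Gamma_m(\zeta)=(\pi_m(\zeta),\pi_m(\bar\zeta))$$
is a holomorphic curve in $X$.

The map $(m,u)\mapsto\Gamma_m(iu)$ identifies $M\times(0,u_*)$ with the set of pairs whose distance lies in $(0,\operatorname{inj}\Sigma)$. That distance is $2\int_0^u\sec u'\,du'$, so $u_*\to\pi/2$ as $\operatorname{inj}\Sigma\to\infty$.

In these coordinates, real translation in $\zeta$ is the geodesic flow, so $J\mathsf G=\partial_u$. The field $\partial_u$ moves the two points apart along the segment joining them, each with speed $\sec u$. It is therefore a function of $u$ times $\nabla u$. Hence
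$$\iota_{\mathsf G}\omega=k(u)\,du,\qquad k(u)\ne0 .$$

Fix $\lambda$ with $\pi/(2+\alpha)<\lambda<\pi/2$, and choose $\Sigma$ with $u_*>\lambda$. Choose $\mu\in C_c^\infty(0,u_*)$ with $\mu\ge0$, $\mu'>-1$ and $\max\mu>\lambda$. Necessarily $\max\mu<u_*<\pi/2$. Define
$$f^0_\tau(m,u)=\Gamma_m\big(iu+i\tau\mu(u)\big),$$
extended by the identity. These maps are diffeomorphisms, because $u\mapsto u+t\mu(u)$ is one.

The maps $f^0_{is}$ form the flow of $-\mu\mathsf G$. This flow is Hamiltonian, with $dH^0=-2\mu k\,du$, and
$$\|Df^0_{is}\|\le C(1+|s|)e^{|s|\max\mu}.$$
So Lemma 2 gives a subcritical model $\Phi^0$.

Choose a compact interval $R$ on which $\mu>\lambda$, and a nonempty open interval $R'\Subset\operatorname{int}R$. Put
$$K=f^0_1(M\times R),\qquad \mathcal O=\{(f^0_t(x),t):x\in M\times R',\ 0<t<1\}.$$
Apply Theorem 3 to $\Psi=\Phi^0+(1-t)\psi_0+t\psi_1$, with $\psi_0,\psi_1$ small. The field $Y$ is Lipschitz-close to $(f_1^0)_*(-\mu\mathsf G)$, which is $\lambda$-expanding on $K$ by Lemma 6.

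If $(f^y(t),t)\in\mathcal O$, then Theorem 3(b) and Gronwall's inequality place $y$ close to $f^0_1(M\times R')$. Since $H^0$ is strictly monotone on $R$, conservation of $H$ keeps the orbit of $y$ in $K$. So $y$ is $\lambda$-unstable.

As $2+\alpha>\pi/\lambda$, the Baire argument proves the theorem for $n=2$. For $n>2$, take the product with $\mathbb P^{n-2}$ and the pulled-back model. ∎

## 7. Proof of Theorem A

**Step 1: analytic cells.** The embedding of a disc bundle of $T^*L$ in $\mathbb R^4$ can be taken real analytic. To see this, approximate it by an analytic embedding. The pulled-back symplectic form differs from the canonical one by a small exact analytic form. The fibrewise Poincaré homotopy and the Green operator of $L$ give a small analytic primitive. Moser's argument then gives an analytic correction on a smaller disc bundle.

Now use analytic Darboux charts, scaling, and action-angle coordinates in the remaining $n-2$ planes. It follows that every nonempty open subset of $X$ contains a *cell*
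$$M\times\mathbb T^{n-2}\times R\subset T^*L\times T^*\mathbb T^{n-2},$$
embedded analytically and symplectically together with a neighbourhood. Here $R$ is a compact box with nonempty interior in the action variables $I=(|p|,I_2,\dots,I_{n-1})$, and $|p|>0$ on $R$. Working through a countable base of $X$, choose pairwise disjoint cells whose interiors have dense union.

**Step 2: a smooth model.** On a cell, let $h(I)$ be a smooth function with support $R$, such that $\partial_1h\ne0$ on a dense subset of $R$. The joint flow $\chi(x,a)$, $a\in\mathbb R^{n-1}$, of the commuting Hamiltonians $I_j$ is real analytic. As a map into $X$, it therefore extends holomorphically to small complex $a$. For small $\vartheta>0$ set
$$f^0_\tau(x)=\chi\big(x,-i\tau\vartheta\,dh(I(x))\big),\qquad|\tau|\le2 .$$
These are diffeomorphisms supported in the cell, and they tend smoothly to the identity as $\vartheta\to0$. For $\tau=is$ they give the flow of $\vartheta h(I)$.

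Do this on all the cells, with $\vartheta$ decreasing sufficiently fast, and use the identity elsewhere. We obtain a smooth family of diffeomorphisms of $X$. Extend it to $\bar S$ by $f^0_{\tau+is}=f^0_\tau\circ f^0_{is}$. Lemma 2 gives an arbitrarily $C^\infty$-small geodesic $\Phi^0$. It is subcritical because its Hamiltonian is $C^2$-small.

In each $R$, choose pairwise disjoint compact boxes on which $\partial_1h\ne0$ and whose interiors have dense union. Transport the corresponding subcells by $f^0_1$, and list them all as $K_1,K_2,\dots$. These compact sets are disjoint, and their interiors have dense union in $X$.

Let $Y^0$ be the Hamiltonian field of the model at $t=1$. Each $K_j$ is $Y^0$-invariant. By Lemma 6, $Y^0$ is $\lambda_j$-expanding on $K_j$ for some $\lambda_j>0$. Let $\widehat K_j\subset X\times\bar S$ be the union of the graphs of the model leaves ending in $K_j$. Its slice at $t+is$ is $K_{j,t}=f^0_t(f^0_1)^{-1}K_j$.

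**Step 3: roughening one subcell.** Let $\psi$ be small and supported in $K_j$. Let $\Phi^{[\psi]}$ be the geodesic from $0$ to $\Phi^0_1+\psi$. By Theorem 3(e), all model leaves outside $\widehat K_j$ remain leaves, and
$$\Phi^{[\psi]}=\Phi^0\quad\text{outside }\widehat K_j.\tag{10}$$
Since leaves are disjoint, every other leaf stays in $\widehat K_j$. Its boundary orbit therefore stays in $K_j$.

Let $U\subset K_{j,t}$ be a coordinate ball, $0<t<1$. By Theorem 3(b) and (c), the set $O=\{y:f^y(t)\in U\}$ is open, nonempty and contained in $K_j$. By Poincaré recurrence, it contains a point $y$ that is a limit point of its own forward orbit. By Lemma 5, $y$ is $\lambda_j$-unstable.

Proposition 4 thus applies, with perturbations supported in $O\subset K_j$. Run the Baire argument in the Fréchet space of smooth functions supported in $K_j$. It gives arbitrarily small $\psi_j$ such that $\Phi^{[\psi_j]}_t$ is nowhere smooth in $\operatorname{int}K_{j,t}$ for every rational $t\in(0,1)$.

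**Step 4: summation.** Choose the $\psi_j$ so small that $\sum_j\psi_j$ converges in $C^\infty$ to an arbitrarily small function. Put
$$\Phi=\Phi^0+\sum_j\big(\Phi^{[\psi_j]}-\Phi^0\big).$$
By (10) and the disjointness of the closed sets $\widehat K_j$, each partial sum agrees locally with a geodesic. It is therefore a geodesic. By continuity in the endpoints, $\Phi$ is the geodesic from $0$ to $\varphi=\Phi^0_1+\sum_j\psi_j$. Theorem 3(a) also lets us arrange $\omega_{\Phi_t}\ge\omega/2$.

On $K_{j,t}$ we have $\Phi_t=\Phi_t^{[\psi_j]}$, and the interiors of these sets have dense union. So $\Phi_t$ is nowhere smooth for every rational $t\in(0,1)$. ∎

By construction, every point of $X\times S$ lies on a holomorphic graph over $S$ along which $\rho+\Phi$ is harmonic.

## 8. Proof of Corollary D

Apply Theorem A to $\mathbb P^{N-1}$, with $\omega=i\partial\bar\partial\log|z|^2$ and $\|\varphi\|_\infty\le\frac12$. The function
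$$G(z,t)=\log|z|^2+\Phi_t([z])+t$$
is psh on $\mathbb C^N\times S$, and $\frac12\le\dot G\le\frac32$. The set $E=\{G(\cdot,1)\le0\}$ is a small smooth perturbation of the ball of radius $e^{-1/2}$. For $z\in\mathbb B\setminus E$, let $t(z)\in(0,1)$ be the solution of $G(z,t)=0$. We claim that $u_E(z)=-t(z)$.

Kiselman's minimum principle [K] says that the infimum over $t$ of a psh function independent of $s$ is psh. Hence, for $p>0$,
$$u_p=p^{-1}\inf_{0<t<1}\big(G(\cdot,t)-pt\big)$$
is psh. It is at most $0$ on $\mathbb B$ and at most $-1$ on $E$. For $p=\dot G(z,t(z))$, convexity in $t$ gives $u_p(z)=-t(z)$. Thus $u_E(z)\ge-t(z)$.

Conversely, lift the holomorphic graph through $([z],t(z))$ to a holomorphic map $\tilde f:S\to\mathbb C^N\setminus\{0\}$. The function $G$ is harmonic along it. After multiplying by a nonvanishing holomorphic function, we may assume that $G(\tilde f(\tau),t)=0$ and $\tilde f(t(z))=z$. For any competitor $u$, the function $u\circ\tilde f+t$ is subharmonic and bounded above, with nonpositive upper limits on $\partial S$. So $u(z)\le-t(z)$, which proves the claim.

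Suppose $u_E$ were smooth on an open subset of $\mathbb B\setminus E$. Its radial derivative is nonzero, by the bounds on $\dot G$. The implicit function theorem would then make $\Phi_t([z])=-t-\log|z|^2$ a smooth function of $([z],t)$ on an open set. This contradicts Theorem A. ∎
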